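\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=3cm,right=2.8cm,top=3.1cm,bottom=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title[Brunn-Minkowski without symmetry]{The dimensional Brunn-Minkowski inequality without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 52A40}

\begin{abstract}
We prove the Brunn-Minkowski inequality with the optimal exponent $\frac1n$ for \emph{every} log-concave measure $\mu$ on $\R^n$ and \emph{all} convex bodies $K$ and $L$ of positive measure:
$$
\mu\big((1-\lambda)K+\lambda L+z\big)^{\frac1n}\ge(1-\lambda)\mu(K)^{\frac1n}+\lambda\mu(L)^{\frac1n}.
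$$
Here $z$ is an explicit multiple of the difference of the $\mu$-barycenters of $K$ and $L$, and no other vector determined by the same data can replace it. Consequently, the concentration function $K\mapsto\sup_x\mu(K+x)$ is $\frac1n$-concave. For symmetric bodies we go beyond log-concavity: the inequality holds, with $z=0$, for all even $(-1)$-concave measures.
\end{abstract}
\maketitle

\section{Introduction}

Our setting is the space $\R^n$, with scalar product $\langle\cdot,\cdot\rangle$ and Euclidean unit ball $B_2^n$. A convex body is a compact convex set with non-empty interior; it is symmetric if $K=-K$. By a \emph{log-concave measure} we mean a non-zero measure $\mu$, finite or not, with density $e^{-V}$, where $V:\R^n\to(-\infty,+\infty]$ is convex and lower semicontinuous. For such a measure the Pr\'ekopa-Leindler inequality gives
$$
\mu((1-\lambda)K+\lambda L)\ge\mu(K)^{1-\lambda}\mu(L)^{\lambda},\qquad\lambda\in[0,1].
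$$
The Lebesgue measure satisfies the stronger, dimensional inequality
\begin{equation}\label{dimbm}
\mu((1-\lambda)K+\lambda L)^{\frac1n}\ge(1-\lambda)\mu(K)^{\frac1n}+\lambda\mu(L)^{\frac1n}.
\end{equation}
A probability measure cannot satisfy (\ref{dimbm}) for all convex bodies, as one sees by sending $L$ to infinity. The position of the sets must therefore be taken into account.

Gardner and Zvavitch \cite{GZ} asked whether the Gaussian measure satisfies (\ref{dimbm}) for convex sets containing the origin. After the counterexample of Nayar and Tkocz \cite{NT}, attention turned to symmetric convex sets and even measures. In this setting, Kolesnikov and Livshyts \cite{KL} proved that if $\nabla^2V\ge k_1\Id$ and $\Delta V\le k_2n$, then (\ref{dimbm}) holds with $\frac1n$ replaced by $\frac cn$, where
$$
c=\frac{2}{(\sqrt{k_2/k_1}+1)^2}.
$$
Eskenazis and Moschidis \cite{EM} reached $c=1$ for the Gaussian measure, and Cordero-Erausquin and Rotem \cite{CR} did so for a class of rotationally invariant measures. Armeniakos, Kolesnikov and Ulivelli \cite{AKU} obtained $c=k_1/k_2$. Exponents depending only on the dimension were found in \cite{Liv}, \cite{EGT}, \cite{Y1}.

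In September 2026, a preprint of OpenAI \cite{OAI} presented a proof of the Log-Brunn-Minkowski conjecture of B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ}. By the results of Saroglou \cite{Sar} and of Livshyts, Marsiglietti, Nayar and Zvavitch \cite{LMNZ}, this yields (\ref{dimbm}) for all even log-concave measures and symmetric convex sets. Liu, Sun and Xiong \cite{LSX} then extended the logarithmic inequality for the Lebesgue measure to bodies with centroid at the origin.

Less is known about (\ref{dimbm}) in the absence of symmetry. For the Gaussian measure and convex sets containing the origin, the exponent $\frac1{2n}$ was obtained in \cite{KL}, and the optimal exponent, which is below $\frac1n$ for $n\ge 2$, was found by Yang \cite{Y2}. Han and Zhu proved (\ref{dimbm}) for the Gaussian measure and convex sets with a common Gaussian barycenter, and a version with barycenter terms in general; see the account in \cite{AKU}.

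\medskip

Our main result removes the symmetry of the measure, the symmetry of the sets, and every assumption on their position. The \emph{$\mu$-barycenter} of $K$ is the point $\frac1{\mu(K)}\int_Kx\,d\mu$.

\begin{theorem}\label{main}
Let $\mu$ be a log-concave measure on $\R^n$. Let $K$ and $L$ be convex bodies of positive measure, with $\mu$-barycenters $p$ and $q$. For $\lambda\in[0,1]$, put
$$
\theta=\frac{\lambda\mu(L)^{\frac1n}}{(1-\lambda)\mu(K)^{\frac1n}+\lambda\mu(L)^{\frac1n}}.
$$
Then
\begin{equation}\label{maineq}
\mu\big((1-\lambda)K+\lambda L+(\theta-\lambda)(q-p)\big)^{\frac1n}\ge(1-\lambda)\mu(K)^{\frac1n}+\lambda\mu(L)^{\frac1n}.
\end{equation}
In particular, (\ref{dimbm}) holds whenever $K$ and $L$ have the same $\mu$-barycenter.
\end{theorem}

Neither the exponent nor the translation vector can be improved; see subsection 6.1. When $\mu$ is even and the bodies are symmetric, $p=q=0$, and we recover the theorem of Kolesnikov and Livshyts with $c=1$ and with no bounds on the Hessian.

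One may also hide the translation in the \emph{concentration function}
$$
Q_\mu(K)=\sup_{x\in\R^n}\mu(K+x).
$$
Like the volume, this functional is translation invariant, and it turns out to satisfy the same inequality.

\begin{corollary}\label{corQ}
For every log-concave probability measure $\mu$ on $\R^n$, all convex bodies $K$ and $L$, and every $\lambda\in[0,1]$,
$$
Q_\mu((1-\lambda)K+\lambda L)^{\frac1n}\ge(1-\lambda)Q_\mu(K)^{\frac1n}+\lambda Q_\mu(L)^{\frac1n}.
$$
\end{corollary}

For smooth $V$, the function $x\mapsto\mu(K+x)$ is smooth and log-concave, so $Q_\mu(K)=\mu(K)$ exactly when $\int_K\nabla V\,d\mu=0$. This condition already appears in \cite{KL}.

If symmetry is kept, then log-concavity may be relaxed instead.

\begin{theorem}\label{heavy}
Let $\Psi:\R^n\to(0,+\infty]$ be an even, lower semicontinuous convex function, and let $\mu$ have density $\Psi^{-\beta}$, where $\beta\ge n+1$. Then (\ref{dimbm}) holds for all symmetric convex bodies $K$ and $L$ and every $\lambda\in[0,1]$.
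\end{theorem}

In the terminology of Borell \cite{Bor}, these are the even $(-1)$-concave measures with a density. The class contains all even log-concave measures (take $\Psi=e^{V/\beta}$), as well as heavy-tailed measures with no rotational symmetry, such as the even marginals of multivariate Cauchy-type laws $\Psi^{-(n+1)}dx$. The statement is false for $0<\beta<n-1$, and we do not settle the range $n-1\le\beta<n+1$.

Both theorems come from a version of Pr\'ekopa's theorem in which each factor of the integrand is dilated at its own rate.

\begin{theorem}\label{prekopa}
Let $U_1,\dots,U_m:[0,1]\times\R^n\to(-\infty,+\infty]$ be lower semicontinuous convex functions, with $U_1=+\infty$ outside a compact set. Let $s_1,\dots,s_m:[0,1]\to(0,\infty)$ be smooth log-concave functions, and put
$$
f_t(x)=\exp\Big(-\sum_{i=1}^mU_i\Big(t,\frac{x}{s_i(t)}\Big)\Big).
$$
If $\int xf_0\,dx=\int xf_1\,dx=0$, then for every $t\in(0,1)$,
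$$
\int f_t\,dx\ge\Big(\int f_0\,dx\Big)^{1-t}\Big(\int f_1\,dx\Big)^{t}.
$$
\end{theorem}

Theorem \ref{prekopa} is a functional counterpart of the inequality of \cite{LSX}, and its proof owes much to recent work. The Bochner-type estimate in moment coordinates (Lemma \ref{lemma2}) is, in substance, the core of \cite{OAI}. Its use without evenness, and the device of minimizing over exponential tilts, are due to \cite{LSX}. Since these are preprints, we prove everything we need from them. The passage from the weight $\lambda$ to the weight $\theta$ follows \cite{LMNZ}. Our contribution is Lemma \ref{lemma3}, which treats an arbitrary convex factor that moves and dilates simultaneously, and the derivation of the results above.

The paper is organized as follows. In Section 2 we state three lemmas and deduce all the theorems from them. The lemmas are proved in Sections 3, 4 and 5. Section 6 contains remarks on sharpness, two further applications of Theorem \ref{prekopa}, and the questions which remain open.

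\section{High-level structure of the proof}

Repeated indices are summed unless a sum is displayed. The symbols $\nabla$ and $\nabla^2$ refer to the space variables, and a dot denotes the derivative in $t$.

\begin{definition}
A probability measure $\nu$ with density $e^{-\Phi}$ is called \emph{regular} if its barycenter is at the origin, $\Phi\in C^\infty(\R^n)$, and $k_1\Id\le\nabla^2\Phi\le k_2\Id$ for some $k_1,k_2>0$.
\end{definition}

The first lemma provides the moment map of a regular measure. Its existence is known in much greater generality \cite{BB}, \cite{CK}; for Hessian bounds see \cite{Kl}, \cite{Fa}.

\begin{lemma}\label{lemma1}
For every regular $\nu$ there is $\varphi\in C^\infty(\R^n)$ such that $k_2^{-1}\Id\le\nabla^2\varphi\le k_1^{-1}\Id$ and $\nabla\varphi$ pushes the measure $e^{-\varphi(y)}dy$ forward to $\nu$.
\end{lemma}

Let $\psi$ be the Legendre transform of $\varphi$, and put
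$$
\tau=(\nabla^2\psi)^{-1}=(\nabla^2\varphi)\circ\nabla\psi,\qquad\delta_j=\partial_j-\partial_j\Phi.
$$
Thus $-\delta_j$ is the formal adjoint of $\partial_j$ in $L^2(\nu)$. Substituting $x=\nabla\varphi(y)$ and integrating by parts in $y$, we obtain the Stein identity of Fathi \cite{Fa}:
\begin{equation}\label{stein}
\int x^ig\,d\nu=\int\tau^{ij}\partial_jg\,d\nu,\qquad\text{that is,}\qquad\delta_j\tau^{ij}=-x^i.
\end{equation}
Since $\tau$ is bounded, this holds for all smooth $g$ such that $g$ and $\nabla g$ grow polynomially. With each $u\in C_c^\infty(\R^n)$ we associate a symmetric matrix field, a vector field and a function, all compactly supported:
\begin{equation}\label{fields}
B=\tau\,\nabla^2u\,\tau,\qquad W^i=\delta_jB^{ij},\qquad F=\delta_iW^i.
\end{equation}

\begin{lemma}\label{lemma2}
Let $\nu$ be regular.
\begin{enumerate}
\item For every $u\in C_c^\infty(\R^n)$,
$$
\int F^2\,d\nu\ge\int\Big(\langle\nabla^2\Phi\,W,W\rangle+\tr(\nabla^2\Phi\,B\tau^{-1}B)\Big)\,d\nu.
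$$
\item The functions $F$ obtained in this way form a dense subspace of the orthogonal complement of the affine functions in $L^2(\nu)$.
\end{enumerate}
\end{lemma}

The right hand side in (1) is linear in $\Phi$. This allows us to treat the terms of a sum one at a time.

\begin{definition}
A function $G$ on $[0,1]\times\R^n$ is called \emph{admissible} if $G(t,x)=U(t,x/s(t))$, where $s>0$ is smooth and log-concave, and $U$ is smooth and convex, with bounded derivatives of each order greater than one.
\end{definition}

\begin{lemma}\label{lemma3}
Let $\nu$ be regular and let $G$ be admissible. Then for all $t\in(0,1)$ and $u\in C_c^\infty(\R^n)$,
$$
\int\Big(\ddot G+2\langle\nabla\dot G,W\rangle+\langle\nabla^2G\,W,W\rangle+\tr(\nabla^2G\,B\tau^{-1}B)\Big)\,d\nu\ge0.
$$
\end{lemma}

\textbf{Proof of Theorem \ref{prekopa}.} For a function $\Phi$ on $\R^n$, let
$$
\cP(\Phi)=\inf_{\xi\in\R^n}\log\int e^{-\Phi(x)+\langle\xi,x\rangle}\,dx.
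$$

\emph{Step 1.} Let $\Phi_t=\sum_{i=0}^mG_i(t,\cdot)$, where the $G_i$ are admissible and $G_0=\varepsilon|x|^2$ with $\varepsilon>0$. We claim that $\cP(\Phi_t)$ is concave in $t$.

The function $\Lambda(t,\xi)=\log\int e^{-\Phi_t+\langle\xi,x\rangle}dx$ is smooth, it is coercive in $\xi$, and its Hessian in $\xi$ is positive definite. Hence it has a unique minimizer $\xi(t)$, which depends smoothly on $t$. Fix $t\in(0,1)$. The probability measure $\nu$ with density proportional to $e^{-\Phi_t+\langle\xi(t),x\rangle}$ is regular, and its potential has Hessian $\nabla^2\Phi_t$. Moreover,
$$
\Lambda_{tt}=\mathrm{Var}_\nu(\dot\Phi_t)-\int\ddot\Phi_t\,d\nu,\qquad\Lambda_{t\xi}=-\mathrm{Cov}_\nu(\dot\Phi_t,x),\qquad\Lambda_{\xi\xi}=\mathrm{Cov}_\nu(x).
$$
Let $\Pi$ be the projection in $L^2(\nu)$ onto the orthogonal complement of the affine functions. Then
\begin{equation}\label{second}
\frac{d^2}{dt^2}\cP(\Phi_t)=\Lambda_{tt}-\langle\Lambda_{\xi\xi}^{-1}\Lambda_{t\xi},\Lambda_{t\xi}\rangle=\int(\Pi\dot\Phi_t)^2\,d\nu-\int\ddot\Phi_t\,d\nu.
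\end{equation}
Apply Lemma \ref{lemma3} to each $G_i$ and add the results. Using Lemma \ref{lemma2} (1) and the identity $\int\langle\nabla\dot\Phi_t,W\rangle\,d\nu=-\int\dot\Phi_tF\,d\nu$, we get
$$
\int\ddot\Phi_t\,d\nu\ge2\int\dot\Phi_tF\,d\nu-\int F^2\,d\nu.
$$
By Lemma \ref{lemma2} (2), we may let $F$ tend to $\Pi\dot\Phi_t$. Thus (\ref{second}) is non-positive.

\emph{Step 2.} We may assume that $f_0$ and $f_1$ have positive integrals. Then each $U_i$ is the supremum of a sequence of affine functions $\ell_{i1},\ell_{i2},\dots$ of $(t,x)$. Put
$$
U_i^k=\frac1k\log\Big(\frac1k\sum_{j=1}^ke^{k\ell_{ij}}\Big),\qquad\Phi_t^k(x)=\frac{|x|^2}{k}+\sum_{i=1}^mU_i^k\Big(t,\frac x{s_i(t)}\Big).
$$
Step 1 applies to $\Phi_t^k$. Since
$$
\max_{j\le k}\ell_{ij}-\frac{\log k}{k}\le U_i^k\le U_i,
$$
we have $e^{-\Phi_t^k}\to f_t$ pointwise. As $U_1=+\infty$ outside a compact set, we may take the first $2^n$ functions $\ell_{1j}$ to be $N(\pm x^1\pm\dots\pm x^n)-C_N$, with $N$ as large as we like. For large $N$ this gives $\Phi_t^k(x)\ge|x|-C$ for all $k\ge2^n$. By dominated convergence, $\int e^{-\Phi_t^k}dx\to\int f_t\,dx$.

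Let $f_0$ and $f_1$ be supported in $RB_2^n$. For $j\in\{0,1\}$ we have $e^{-\Phi_j^k}\ge e^{-R^2/k}f_j$. Also, $\int e^{\langle\xi,x\rangle}f_j\,dx\ge\int f_j\,dx$ for all $\xi$, by Jensen's inequality and the centering assumption. Therefore, by Step 1,
$$
\log\int e^{-\Phi_t^k}dx\ge\cP(\Phi_t^k)\ge(1-t)\log\int f_0\,dx+t\log\int f_1\,dx-\frac{R^2}k.
$$
It remains to let $k\to\infty$. $\square$

\medskip

\textbf{Proof of Theorem \ref{main}.} We may assume that $\lambda\in(0,1)$. Let $S$ be the right hand side of (\ref{maineq}), and put
$$
\alpha_0=S\mu(K)^{-\frac1n},\qquad\alpha_1=S\mu(L)^{-\frac1n},\qquad\alpha_t=(1-t)\alpha_0+t\alpha_1.
$$
Then $(1-\theta)\alpha_0=1-\lambda$ and $\theta\alpha_1=\lambda$, so that $\alpha_\theta=1$. Let
$$
C_t=(1-t)\alpha_0(K-p)+t\alpha_1(L-q).
$$
The set $\{(t,x):t\in[0,1],\ x\in C_t\}$ is compact and convex. Let $U_1$ be $0$ on this set and $+\infty$ elsewhere, and let
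$$
U_2(t,x)=V(x+(1-t)p+tq),\qquad s_1(t)=1,\qquad s_2(t)=\alpha_t.
$$
In the notation of Theorem \ref{prekopa}, $f_0(x)=(1_Ke^{-V})(p+x/\alpha_0)$. This function has barycenter at the origin, and its integral is $\alpha_0^n\mu(K)=S^n$. The same is true of $f_1$. Hence
$$
S^n\le\int f_\theta\,dx=\mu\big(C_\theta+(1-\theta)p+\theta q\big).
$$
The set on the right is $(1-\lambda)K+\lambda L+(\theta-\lambda)(q-p)$. $\square$

\medskip

\textbf{Proof of Corollary \ref{corQ}.} Apply Theorem \ref{main} to translates $K+x$ and $L+y$ of positive measure. The set on the left of (\ref{maineq}) is then a translate of $(1-\lambda)K+\lambda L$. Take the supremum over $x$ and $y$. $\square$

\medskip

\textbf{Proof of Theorem \ref{heavy}.} We may assume that $\mu\ne0$ and $\lambda\in(0,1)$. Then $K$ and $L$ have finite positive measure. Define $S$, $\theta$, $\alpha_t$, $C_t$ and $U_1$ as in the proof of Theorem \ref{main}, with $p=q=0$. For $r>0$, put
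$$
w_t(r)=\int1_{C_t}\Big(\frac xr\Big)\exp\Big(-r\Psi\Big(\frac{x}{r\alpha_t}\Big)\Big)dx=(r\alpha_t)^n\int_{C_t/\alpha_t}e^{-r\Psi(x)}\,dx.
$$
Since $\int_0^\infty r^{\beta-1}e^{-r\Psi}dr=\Gamma(\beta)\Psi^{-\beta}$, we have
\begin{equation}\label{laplace}
\int_0^\infty r^{\beta-n-1}w_t(r)\,dr=\Gamma(\beta)\,\alpha_t^n\,\mu(C_t/\alpha_t).
\end{equation}
Fix $r_0,r_1>0$ and let $r_t=(1-t)r_0+tr_1$. The function $U_2(t,x)=r_t\Psi(x/r_t)$ is convex, being the perspective of $\Psi$ composed with an affine map. Apply Theorem \ref{prekopa} with $s_1(t)=r_t$ and $s_2(t)=\alpha_t$. The functions $f_t$ are even, and we get
$$
w_\theta\big((1-\theta)r_0+\theta r_1\big)\ge w_0(r_0)^{1-\theta}w_1(r_1)^\theta.
$$
As $\beta\ge n+1$, the weight $r^{\beta-n-1}$ is log-concave, so the functions $r^{\beta-n-1}w_t(r)$ satisfy the same inequality. The quantity (\ref{laplace}) equals $\Gamma(\beta)S^n$ at $t=0$ and at $t=1$. By the Pr\'ekopa-Leindler inequality on $(0,\infty)$, it is at least $\Gamma(\beta)S^n$ at $t=\theta$. This is (\ref{dimbm}). $\square$

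\section{Proof of Lemma \ref{lemma1}}

We use Caffarelli's contraction theorem \cite{Caf2} in the following form (see, e.g., \cite{CP}). If $e^{-V_1}$ and $e^{-V_2}$ are probability densities on $\R^n$ with $\nabla^2V_1\le a_1\Id$ and $\nabla^2V_2\ge a_2\Id$, where $a_1,a_2>0$, then the Brenier map from the first to the second is $\sqrt{a_1/a_2}$-Lipschitz. By mollification, the Hessian bounds may be understood in the sense of distributions.

Let $\mathcal C$ be the set of $\varphi\in C^1(\R^n)$ with $\varphi(0)=0$, $\nabla\varphi(0)=0$ and $k_2^{-1}\Id\le\nabla^2\varphi\le k_1^{-1}\Id$ in the sense of distributions. It is convex, and it is compact for locally uniform $C^1$ convergence. Given $\varphi\in\mathcal C$, let $\nabla\tilde\varphi$ be the Brenier map from the normalized measure $e^{-\varphi}dy$ to $\nu$. The contraction theorem, applied to this map and to its inverse, gives $k_2^{-1}\Id\le\nabla^2\tilde\varphi\le k_1^{-1}\Id$. Let $y_0$ be the minimum point of $\tilde\varphi$, and define
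$$
T\varphi=\tilde\varphi(\cdot+y_0)-\tilde\varphi(y_0)\in\mathcal C.
$$

The map $T$ is continuous. Indeed, let $\varphi_k\to\varphi$. The maps $\nabla\tilde\varphi_k$ are uniformly Lipschitz and push a tight family of measures to $\nu$, so they are bounded at the origin. Every limit point is the gradient of a convex function which pushes the normalized measure $e^{-\varphi}dy$ to $\nu$, and hence equals $\nabla\tilde\varphi$. The minimum points converge by uniform convexity.

By the Schauder-Tychonoff theorem, $T\varphi=\varphi$ for some $\varphi\in\mathcal C$. Then $\nabla\tilde\varphi(y)=\nabla\varphi(y-y_0)$, and since $\nu$ is centered,
$$
\int\nabla\varphi(y-y_0)e^{-\varphi(y)}dy=0=\int\nabla\varphi(y)e^{-\varphi(y)}dy.
$$
But $\langle\nabla\varphi(y)-\nabla\varphi(y-y_0),y_0\rangle\ge|y_0|^2/k_2$ for all $y$, so $y_0=0$. After adding a constant to $\varphi$, the map $\nabla\varphi$ pushes $e^{-\varphi}dy$ to $\nu$.

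Finally, the uniformly convex $C^{1,1}$ function $\varphi$ solves $\det\nabla^2\varphi=e^{\Phi(\nabla\varphi)-\varphi}$, and the right hand side is positive and locally Lipschitz. By Caffarelli's interior estimates \cite{Caf1}, $\varphi$ is locally $C^{2,\alpha}$. Schauder theory then shows that it is smooth. $\square$

\section{Proof of Lemma \ref{lemma2}}

Lower indices on $u$, $\varphi$, $\psi$ and $\Phi$ denote partial derivatives.

\subsection{The Bochner-type estimate}
Put $M=\tau\nabla^2u=B\tau^{-1}$, with entries $M^i_b=\tau^{ia}u_{ab}$, and let $DW$ be the matrix with entries $\partial_kW^i$. From the commutation rule
\begin{equation}\label{comm}
\partial_k\delta_j=\delta_j\partial_k-\Phi_{jk}
\end{equation}
and two integrations by parts, we obtain Bochner's formula
$$
\int F^2\,d\nu=\int\Big(\tr\big((DW)^2\big)+\langle\nabla^2\Phi\,W,W\rangle\Big)d\nu.
$$
So it suffices to prove that
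\begin{equation}\label{toshow}
\int\tr\big((DW)^2\big)\,d\nu\ge J:=\int\tr(\nabla^2\Phi\,B\tau^{-1}B)\,d\nu.
\end{equation}

We first show that $DW\,\tau$ is symmetric. The expression $\tau^{bj}\partial_j\tau^{ia}=\varphi_{iab}\circ\nabla\psi$ is symmetric in $i,a,b$. Together with (\ref{stein}), this gives
$$
W^i=\tau^{bj}\partial_jM^i_b-x^bM^i_b=\tau^{ik}\big(\tau^{ab}u_{abk}+(\partial_k\tau^{ab})u_{ab}-x^bu_{bk}\big)=\tau^{ik}\partial_kw,
$$
where $w=\tr(\tau\nabla^2u)-\langle x,\nabla u\rangle+u$. Equivalently, $W=(\nabla\tilde w)\circ\nabla\psi$ with $\tilde w=w\circ\nabla\varphi$. Hence $DW+M=\Sigma\tau^{-1}$, where $\Sigma=(\nabla^2\tilde w)\circ\nabla\psi+B$ is symmetric. Such a matrix has real eigenvalues, so the trace of its square is non-negative:
\begin{equation}\label{square}
\tr\big((DW)^2\big)\ge-2\tr(DW\,M)-\tr(M^2).
\end{equation}

Next, for smooth matrix fields $A$ and $N$, with $N$ compactly supported, (\ref{comm}) implies
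$$
-\int\partial_k(\delta_jA^{ij})\,N^k_i\,d\nu=\int\Big(\tr(\nabla^2\Phi\,NA)+\partial_kA^{ij}\,\partial_jN^k_i\Big)d\nu.
$$
We apply this to $(A,N)=(B,M)$ and to $(A,N)=(\tau,M^2)$. In both cases $NA=B\tau^{-1}B$. Using (\ref{stein}) in the second case, we get
$$
-\int\tr(DW\,M)\,d\nu=J+\int e_1\,d\nu,\qquad\int\tr(M^2)\,d\nu=J+\int e_2\,d\nu,
$$
where
$$
e_1=\partial_kB^{ij}\,\partial_jM^k_i,\qquad e_2=\partial_k\tau^{ij}\,\partial_j(M^2)^k_i.
$$
In view of (\ref{square}), the estimate (\ref{toshow}) follows once we know that $2e_1\ge e_2$ pointwise.

Both $e_1$ and $e_2$ are complete contractions of tensors built from $u$ and $\psi$, so they are invariant under linear changes of coordinates. At a given point we may thus assume that $\nabla^2\psi=\Id$ and $\nabla^2u=\mathrm{diag}(h_1,\dots,h_n)$. At this point, without summation,
\begin{align*}
\partial_k\tau^{ij}&=-\psi_{ijk},&\partial_kB^{ij}&=u_{ijk}-(h_i+h_j)\psi_{ijk},\\
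\partial_jM^k_i&=u_{ijk}-h_i\psi_{ijk},&\partial_j(M^2)^k_i&=(h_i+h_k)(u_{ijk}-h_i\psi_{ijk}).
\end{align*}
Therefore
$$
2e_1-e_2=\sum_{i,j,k}(u_{ijk}-h_i\psi_{ijk})\big(2u_{ijk}-(h_i+2h_j-h_k)\psi_{ijk}\big).
$$
Averaging the summand over the six permutations of $(i,j,k)$, we rewrite this as
$$
\sum_{i,j,k}\Big[2\Big(u_{ijk}-\frac{h_i+h_j+h_k}3\psi_{ijk}\Big)^2+\frac{(h_i-h_j)^2+(h_j-h_k)^2+(h_k-h_i)^2}{18}\psi_{ijk}^2\Big],
$$
which is non-negative. This proves part (1).

\subsection{Density}
For smooth $f$, two integrations by parts give
\begin{equation}\label{pair}
\int Ff\,d\nu=\int\tr(\tau\nabla^2u\,\tau\nabla^2f)\,d\nu.
\end{equation}
In particular, $F$ is orthogonal to the affine functions. Conversely, let $f\in L^2(\nu)$ be orthogonal to every $F$. We must show that $f$ is affine. In the sense of distributions,
$$
\partial_a\partial_b\big(e^{-\Phi}\tau^{ia}\tau^{bj}\partial_i\partial_jf\big)=0.
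$$
This equation is elliptic with smooth coefficients, so $f$ is smooth.

Fix a smooth cutoff $0\le\chi_0\le1$, equal to $1$ on $B_2^n$ and supported in $2B_2^n$. For $R\ge1$ put $\chi(x)=\chi_0(x/R)$, and let
$$
X=\|\chi^2\nabla^2f\|_{L^2(\nu)},\qquad Y=\|\chi\nabla f\|_{L^2(\nu)}.
$$
Below, the constants $C$ do not depend on $R$. The right hand side of (\ref{pair}) vanishes for $u=\chi^4f$, and
$$
\|\nabla^2u-\chi^4\nabla^2f\|\le C\chi^2\big(R^{-1}\chi|\nabla f|+R^{-2}|f|\big).
$$
The two-sided bounds on $\tau$ and the Cauchy-Schwarz inequality now yield
\begin{equation}\label{X}
X\le C(R^{-1}Y+R^{-2}).
\end{equation}
On the support of $\chi$ we have $|\nabla\Phi|\le CR$, and so
$$
Y^2=-\int f\Big(\chi^2\big(\Delta f-\langle\nabla\Phi,\nabla f\rangle\big)+2\chi\langle\nabla\chi,\nabla f\rangle\Big)d\nu\le C(X+RY).
$$
These two estimates give $Y\le CR$, and then $X\le C$. Hence $\nabla^2f\in L^2(\nu)$. The Poincar\'e inequality $\mathrm{Var}_\nu(g)\le k_1^{-1}\int|\nabla g|^2d\nu$ (see \cite{BL}), applied to truncations of $\partial_if$, shows that $\nabla f\in L^2(\nu)$. Thus $Y$ is bounded, and (\ref{X}) gives $X\to0$ as $R\to\infty$. We conclude that $\nabla^2f=0$. $\square$

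\section{Proof of Lemma \ref{lemma3}}

Let $G(t,x)=U(t,x/s(t))$ and $\sigma=\dot s/s$. The log-concavity of $s$ means that $\dot\sigma\le0$. Fix $t\in(0,1)$ and $x,v\in\R^n$, and consider the curve
$$
y(r)=\frac{s(r)}{s(t)}\Big(x+(r-t)\big(v-\sigma(t)x\big)\Big).
$$
Since $y(r)/s(r)$ is affine in $r$, the function $r\mapsto G(r,y(r))$ is convex. At $r=t$ we have
$$
y=x,\qquad y'=v,\qquad y''=(\dot\sigma-\sigma^2)x+2\sigma v.
$$
Differentiating twice, we find that
\begin{equation}\label{pointwise}
\ddot G+2\langle\nabla\dot G,v\rangle+\langle\nabla^2G\,v,v\rangle\ge(\sigma^2-\dot\sigma)\langle x,\nabla G\rangle-2\sigma\langle v,\nabla G\rangle.
\end{equation}
We take $v=W(x)$ and integrate; all derivatives of $G$ grow at most polynomially. The function $G(t,\cdot)$ is convex, so (\ref{stein}) and (\ref{fields}) give
$$
\int\langle x,\nabla G\rangle\,d\nu=\int\tr(\nabla^2G\,\tau)\,d\nu\ge0,\qquad\int\langle W,\nabla G\rangle\,d\nu=-\int\tr(\nabla^2G\,B)\,d\nu.
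$$
In particular, the term with $\dot\sigma$ may be dropped from the integral of (\ref{pointwise}). The integral in the lemma is therefore at least
$$
\int\tr\Big(\nabla^2G\,\big(\sigma^2\tau+2\sigma B+B\tau^{-1}B\big)\Big)d\nu=\int\tr\Big(\nabla^2G\,(B+\sigma\tau)\tau^{-1}(B+\sigma\tau)\Big)d\nu.
$$
The last integrand is the trace of a product of two positive semi-definite matrices, and so it is non-negative. $\square$

\section{Concluding remarks}

\subsection{Sharpness}
Small concentric balls around a point where the density is positive and continuous show that, for any given $\mu$, the exponent $\frac1n$ cannot be increased. The translation in Theorem \ref{main} is also forced.

\begin{proposition}
Fix $\lambda\in(0,1)$, $a,b>0$ and $p,q,z\in\R^n$. Put $S=(1-\lambda)a+\lambda b$ and $\theta=\lambda b/S$. Suppose that
$$
\mu((1-\lambda)K+\lambda L+z)^{\frac1n}\ge S
$$
for every log-concave $\mu$ and all convex bodies $K,L$ with measures $a^n,b^n$ and $\mu$-barycenters $p,q$. Then $z=(\theta-\lambda)(q-p)$.
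\end{proposition}

\begin{proof}
Let $\mu$ have density $e^{-n\langle\xi,x\rangle}/\mathrm{vol}(B_2^n)$, with $\xi$ small. The ball with center $c$ and radius $r$ has $\mu$-barycenter $c+O(|\xi|)$, and the $n$-th root of its measure is $r(1-\langle\xi,c\rangle)+O(|\xi|^2)$. By the implicit function theorem there are balls $K$ and $L$ with the prescribed data. Their radii are $a(1+\langle\xi,p\rangle)$ and $b(1+\langle\xi,q\rangle)$, up to $O(|\xi|^2)$. Hence
$$
\mu((1-\lambda)K+\lambda L+z)^{\frac1n}=S\big(1+\langle\xi,(\theta-\lambda)(q-p)-z\rangle\big)+O(|\xi|^2).
$$
This is at least $S$ for all small $\xi$, so the linear term vanishes.
\end{proof}

To see that Theorem \ref{heavy} fails for $0<\beta<n-1$, let $\Psi(x)=\max(\varepsilon,|x|-1)$ and $m(r)=\mu(rB_2^n)$. For $r>1+\varepsilon$, the derivative $m'(r)$ is a constant multiple of $r^{n-1}(r-1)^{-\beta}$ and does not depend on $\varepsilon$. Fix $r>\frac{n-1}{n-1-\beta}$, so that $m''(r)>0$. As $\varepsilon\to0$ we have $m(r)\to\infty$. Thus $mm''>(1-\frac1n)(m')^2$ for small $\varepsilon$, and $m^{1/n}$ is not concave.

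\subsection{Two further applications}
The (B)-inequality, proved for the Gaussian measure in \cite{CFM} and for even log-concave measures in \cite{OAI}, also has a form which needs no symmetry.

\begin{proposition}
For every log-concave probability measure $\mu$ and every convex body $K$, the function $r\mapsto Q_\mu(e^rK)$ is log-concave on $\R$.
\end{proposition}

\begin{proof}
For $j=0,1$, let $e^{r_j}K+x_j$ have positive measure and $\mu$-barycenter $p_j$. Put $y_j=e^{-r_j}(p_j-x_j)$. Let $U_1(t,x)$ be $0$ if $x+(1-t)y_0+ty_1\in K$, and $+\infty$ otherwise. Apply Theorem \ref{prekopa} with
$$
s_1(t)=e^{(1-t)r_0+tr_1},\qquad U_2(t,x)=V(x+(1-t)p_0+tp_1),\qquad s_2(t)=1.
$$
For $j=0,1$, the function $f_j$ is centered and has integral $\mu(e^{r_j}K+x_j)$, while $\int f_t\,dx$ is the measure of a translate of $s_1(t)K$. Take the supremum over $x_0$ and $x_1$.
\end{proof}

Theorem \ref{main} also extends to functions. For even functions and a class of rotationally invariant measures, the next statement is due to Cordero-Erausquin and Eskenazis \cite{CE}.

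\begin{proposition}
Let $\mu$ be log-concave, $\kappa>0$ and $\lambda\in(0,1)$. Let $h_0,h_1\ge0$ be continuous concave functions on convex bodies $K,L$, and let $h\ge0$ be a measurable function on $\R^n$ with
$$
h((1-\lambda)x+\lambda y)\ge(1-\lambda)h_0(x)+\lambda h_1(y),\qquad x\in K,\ y\in L.
$$
Suppose that the measures $1_Kh_0^\kappa\mu$ and $1_Lh_1^\kappa\mu$ have positive masses $a^{n+\kappa},b^{n+\kappa}$ and barycenters $p,q$. Put $S=(1-\lambda)a+\lambda b$ and $\theta=\lambda b/S$. Then
$$
\int h\big(x-(\theta-\lambda)(q-p)\big)^\kappa\,d\mu(x)\ge S^{n+\kappa}.
$$
\end{proposition}

\begin{proof}
Repeat the proof of Theorem \ref{main} with $\alpha_0=S/a$, $\alpha_1=S/b$ and $U_1=-\kappa\log H$. Here, for $x\in C_t$, the value $H(t,x)$ is the maximum of $(1-t)\alpha_0h_0(y)+t\alpha_1h_1(y')$ over all $y\in K$, $y'\in L$ with $x=(1-t)\alpha_0(y-p)+t\alpha_1(y'-q)$; elsewhere $U_1=+\infty$. The function $H$ is concave and upper semicontinuous, since the region between zero and its graph is the convex hull of two compact sets. The functions $f_0$ and $f_1$ are centered and have integral $S^{n+\kappa}$. Finally, $H(\theta,x)\le h(x+(1-\lambda)p+\lambda q)$.
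\end{proof}

\subsection{Open questions}
We do not know whether Theorem \ref{heavy} holds for $n-1\le\beta<n+1$; in particular, it is not proved for all even convex measures, which correspond to $\beta\ge n$. Nor do we know whether it has a non-symmetric version. The barycenter of $1_Ke^{-r\Psi}$ moves with $r$, so our argument would require a different translation for each $r$.

Convexity of the sets cannot be dropped from Theorem \ref{main}: for the Gaussian measure on $\R$, take $K=[-1,1]$ and let $L$ be a symmetric pair of distant intervals. This example does not contradict Corollary \ref{corQ}, and we do not know whether the corollary holds for all compact sets.

\end{document}
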